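\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1.} }
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.} \itshape}{\par\medskip}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{center}
{\Large\bf Saving a Power of $k$ in the Sieve Bound\\[3pt] for Prime $k$-Tuples}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract:} Selberg's sieve bounds the number of prime $k$-tuples
up to $x$ by $2^kk!$ times the value conjectured by Hardy and Littlewood. We show
that this factor can be replaced by $k^{-1/12+o(1)}2^kk!$ as $k\to\infty$, and
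that it can be lowered for every $k\ge4$.

The main tool is Lemma 5, an estimate for short Kloosterman sums with arbitrary
coefficients. On average over smooth moduli, a sum of length $D$ saves a factor
$D^{1/6-\eps}$, however small a power of the modulus $D$ may be. Beyond elementary
facts, the proofs use only Weil's bound and the two lemmas quoted in Section 1.

\sect{1}
Fix an integer $k\ge2$ and a system $\cL$ of linear forms with integer
coefficients,
\[
L_i(n)=a_in+b_i\quad(1\le i\le k),\qquad a_i\ge1,\qquad
a_ib_j\ne a_jb_i\quad(i\ne j).\tag{1.1}
\]
Write $N(p)$ for the number of roots of $L_1\cdots L_k$ modulo the prime $p$. We
suppose that $\cL$ is admissible, that is, $N(p)<p$ for every $p$, and put
\[
\mathfrak S(\cL)=\prod_p\Bigl(1-\frac{N(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-k}.
\tag{1.2}
\]
Let $\pi(x;\cL)$ count the positive integers $n\le x$ for which all the $L_i(n)$
are prime. Let $C_k$ be the least constant such that
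\[
\pi(x;\cL)\le(C_k+o(1))\,\mathfrak S(\cL)\frac{x}{(\log x)^k}
\qquad(x\to\infty)\tag{1.3}
\]
for each fixed admissible system of $k$ forms. The Hardy--Littlewood conjecture
predicts that $C_k=1$.

Selberg's sieve gives the classical bound
\[
C_k\le2^kk!\,;\tag{1.4}
\]
see [4, Chapter 5], or [2] for explicit estimates. Taking one of the forms to be
prime from the outset and using the Bombieri--Vinogradov theorem gives instead
\[
C_k\le4^{k-1}(k-1)!,\tag{1.5}
\]
which is better than $(1.4)$ only for $k=2,3$. For twin primes the constant $4$
has been reduced many times; see Pascadi [11] for a recent value. For large $k$
we know of no improvement on $(1.4)$ in the literature.

Our purpose is to prove that, for each $\gamma<\frac1{12}$,
\[
C_k\le k^{-\gamma}\,2^kk!\qquad(k\ge k_0(\gamma)),\tag{1.6}
\]
and that $(1.4)$ is a strict inequality for every $k\ge4$. These assertions make
up the Theorem in Section 6.

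\medskip
The bound $(1.4)$ comes from treating the remainder terms of the sieve trivially,
which confines the moduli to $[1,x]$. Beyond that range one meets the sums
\[
K(c;q)=\sum_{\substack{d\le D\\(d,q)=1}}\alpha_d\,
e\Bigl(\frac{c\bar d}q\Bigr),\qquad|\alpha_d|\le1.\tag{1.7}
\]
Here $d$ is the part of the modulus attached to one form, and $q$ is the part
attached to all the others. Even for the form with the largest share, $D$ is
typically only about $q^{(\log k)/k}$.

The closest earlier work concerns the Brun--Titchmarsh theorem for moduli
$x^\theta$ with $\theta$ near $1$. Friedlander and Iwaniec [3] brought its constant
below $2$ by means of Karatsuba's method [7] for very short bilinear Kloosterman
sums, and Bourgain and Garaev [1] obtained $2-c_1(1-\theta)^2$. In that method the
exponent of $D$ saved tends to zero with $(\log D)/\log q$. The same happens in
Heath-Brown's $q$-analogue of van der Corput's method [5]. For $(1.6)$ we need an
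exponent that stays bounded away from zero.

We obtain one by averaging the differencing step over the factor of the modulus
that it removes. The length of the sum is then squared along with the required
saving, so the step can be repeated without loss in the exponent. For this the
moduli have to factor freely. That a Selberg sieve of large dimension can be
restricted to smooth moduli at little cost, in order to factor its remainder
term, is an idea of Motohashi and Pintz [10], also used by Zhang [14]. We combine
it with the multidimensional weights of Maynard [9] and Tao, in the form given to
them in [12].

\medskip
We quote two results. The first is Young's large sieve for rational numbers
[13, Theorem 1.3]. For $\xi=u/v\ne0$ in lowest terms, put
$\mathrm{ht}(\xi)=|uv|$ and $\chi(\xi)=\chi(u)\overline\chi(v)$.

\begin{stmt}{Lemma 1}
For $F,Y\ge1$, $\eps>0$ and any complex numbers $\beta_\xi$,
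\[
\sum_{f\le F}\ \sumstar_{\chi\bmod f}
\Bigl|\sum_{\mathrm{ht}(\xi)\le Y}\beta_\xi\chi(\xi)\Bigr|^2
\ll_\eps(F^2+Y)^{1+\eps}\sum_{\mathrm{ht}(\xi)\le Y}|\beta_\xi|^2,\tag{1.8}
\]
where the asterisk restricts the sum to primitive characters.
\end{stmt}

\noindent
The second evaluates the main term of the sieve. It is Lemma 4.1 in the arXiv
version of [12]. Let $W$ be the product of the primes up to $\log\log\log x$.

\begin{stmt}{Lemma 2}
Let $F_i,\tilde F_i$ $(1\le i\le k)$ be fixed smooth real functions of compact
support on $[0,\infty)$. Then, as $x\to\infty$,
\[
\begin{split}
\sum\prod_{i=1}^k&\frac{\mu(d_i)\mu(d_i')}{[d_i,d_i']}
F_i\Bigl(\frac{\log d_i}{\log x}\Bigr)
\tilde F_i\Bigl(\frac{\log d_i'}{\log x}\Bigr)\\
&=\Bigl(\prod_{i=1}^k\int_0^\infty F_i'(t)\tilde F_i'(t)\,dt+o(1)\Bigr)
\Bigl(\frac{W}{\varphi(W)\log x}\Bigr)^k,
\end{split}\tag{1.9}
\]
the sum being over all $d_i,d_i'$ for which $[d_1,d_1'],\dots,[d_k,d_k'],W$ are
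pairwise coprime.
\end{stmt}

\noindent{\it Convention.} We write $e(t)=e^{2\pi it}$, and a bar over an integer
denotes its inverse modulo the denominator. The notation $q\sim B$ means
$B/2<q\le B$. An integer is $y$-smooth if it has no prime factor exceeding $y$.
The letter $\eps$ denotes an arbitrarily small positive number, not always the
same. Implied constants in Sections 2--4 are uniform in the integer $c$ and in
the coefficients. In Sections 5--6 they may depend on $\cL$ and on anything else
declared fixed. We use freely the divisor bound, and the fact that there are
$O(Y^{1/2})$ square-full integers up to $Y$.

\sect{2}
We begin with a class of sums which is preserved by differencing. For $U,V\ge1$,
we say that a complex function $\nu(u,v)$ of two integers is of {\it type}
$(U,V)$ if it is supported on pairs satisfying
\[
1\le|u|\le U,\qquad1\le v\le V,\qquad p\,\|\,v\ \Rightarrow\ p\nmid u,\tag{2.1}
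\]
and if
\[
\sum_u|\nu(u,v)|\le1\quad\text{for every }v.\tag{2.2}
\]
The fractions $u/v$ need not be reduced. Given an integer $c$, put
\[
S(\nu;q)=\sum_{\substack{u,v\\(v,q)=1}}\nu(u,v)\,
e\Bigl(\frac{cu\bar v}q\Bigr).\tag{2.3}
\]
If $(u,v)$ and $(u',v')$ both satisfy $(2.1)$, then
\[
p\,\|\,vv'\ \Rightarrow\ p\nmid uv'-u'v.\tag{2.4}
\]
Indeed, if $p\,\|\,v$ and $p\nmid v'$, say, then $p$ divides $u'v$ but not $uv'$.

Let $1\le B\le V$, $q\sim B$ and $r\ge1$. We do not assume that $(q,r)=1$. Sort the
terms of $S(\nu;qr)$ by the class of $u\bar v$ modulo $q$. There are at most $B$
classes, so Cauchy's inequality gives
\[
|S(\nu;qr)|^2\le B\sum_{\substack{(vv',qr)=1\\q\,\mid\,uv'-u'v}}
\nu(u,v)\overline{\nu(u',v')}\,
e\Bigl(\frac{uv'-u'v}q\cdot\frac{c\,\overline{vv'}}r\Bigr).\tag{2.5}
\]
If $uv'=u'v$, then $vv'$ is square-full by $(2.4)$. This leaves $O(V^{1+\eps})$
pairs $v,v'$, and by $(2.2)$ each contributes at most $1$ in absolute value to the
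sum in $(2.5)$.

We sum the remaining terms over $q\sim B$ before taking any absolute value. The
result is exactly $S(\nu^*;r)$, where $\nu^*(0,z)=0$ and
\[
\nu^*(w,z)=\sum_{\substack{q\sim B\\(q,z)=1}}\ \sum_{vv'=z}\
\sum_{uv'-u'v=qw}\nu(u,v)\overline{\nu(u',v')}\qquad(w\ne0).\tag{2.6}
\]
This function does not depend on $r$. It is supported on $|w|\le4UV/B$ and
$z\le V^2$, and by $(2.4)$ its support satisfies the last condition in $(2.1)$.
Given $u,v,u',v'$, the variable $q$ has to divide a non-zero integer of size at
most $2UV$, and it then determines $w$. Hence $(2.2)$ gives
\[
\sum_w|\nu^*(w,z)|\le\tau(z)\max_{n\le2UV}\tau(n)\ll(UV)^\eps.\tag{2.7}
\]
On dividing $\nu^*$ by a factor of this size, we arrive at the following.

\begin{stmt}{Lemma 3}
Let $\nu$ be of type $(U,V)$, and let $1\le B\le V$. There is a function $\nu'$ of
type $(4UV/B,V^2)$, depending only on $\nu$ and $B$, such that for every $r\ge1$
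\[
\frac1B\sum_{q\sim B}|S(\nu;qr)|^2\ll(UV)^\eps\bigl(BV+|S(\nu';r)|\bigr).\tag{2.8}
\]
\end{stmt}

\sect{3}
Next we estimate $S(\nu;r)$ on average over $r\le R$ with $(r,c)=1$. The result
will be non-trivial when $R$ lies well between $U$ and $V$.

In $(2.3)$, with modulus $r$, put $g=(u,r)$, $u=gu_1$ and $r=gr_1$. Since
$(cu_1v,r_1)=1$, we have
\[
e\Bigl(\frac{cu_1\bar v}{r_1}\Bigr)=\frac1{\varphi(r_1)}
\sum_{\chi\bmod r_1}\mathfrak g(\overline\chi)\chi(cu_1)\overline\chi(v).\tag{3.1}
\]
The Gauss sum here satisfies $|\mathfrak g(\overline\chi)|\le f^{1/2}$, where $f$ is
the conductor of $\chi$. Writing $r_1=tf$, we get
\[
\sum_{\substack{r\le R\\(r,c)=1}}|S(\nu;r)|\le
\sum_{gt\le R}\ \sum_{m\ge1}\ \sum_{f\le R/gt}\frac{f^{1/2}}{\varphi(tf)}
\sumstar_{\chi\bmod f}|T_{g,t,m}(\chi)|,\tag{3.2}
\]
where
\[
T_{g,t,m}(\chi)=\sum_{\substack{(u_1,v)=m\\(u_1,t)=(v,gt)=1}}
\nu(gu_1,v)\,\chi(u_1/m)\overline\chi(v/m).\tag{3.3}
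\]
We have separated the terms according to $m=(u_1,v)$ and dropped the factor
$|\chi(m)|^2\le1$.

For fixed $g,t,m$ the rational numbers $u_1/v$ in $(3.3)$ are distinct, and their
height is at most $UV/g$. Let $m^*$ be the least square-full multiple of $m$. Every
prime factor of $m$ divides both $u$ and $v$, so $(2.1)$ forces $m^*\mid v$. In
particular we may assume that $m^*\le V$. By $(2.2)$ the sum of the squared
absolute values of the coefficients in $(3.3)$ is at most $V/m^*$. By Cauchy's
inequality and Lemma 1, the sum over $f$ and $\chi$ in $(3.2)$ is therefore
\[
\ll(RUV)^\eps\,\frac1t\Bigl(\frac R{gt}\Bigr)^{1/2}
\Bigl(\frac{R^2+UV}g\Bigr)^{1/2}\Bigl(\frac V{m^*}\Bigr)^{1/2}.\tag{3.4}
\]
The sum over $t$ converges, the sum over $g$ costs a logarithm, and
\[
\sum_{m:\ m^*\le V}(m^*)^{-1/2}\le
\sum_{\substack{n\le V\\n\ \text{square-full}}}\frac{\tau(n)}{n^{1/2}}
\ll V^\eps.\tag{3.5}
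\]
This proves the next lemma.

\begin{stmt}{Lemma 4}
If $\nu$ is of type $(U,V)$ and $R\ge1$, then
\[
\frac1{RV}\sum_{\substack{r\le R\\(r,c)=1}}|S(\nu;r)|
\ll(RUV)^\eps\Bigl(\frac RV+\frac UR\Bigr)^{1/2}.\tag{3.6}
\]
\end{stmt}

\sect{4}
We now return to the sums $(1.7)$. Fix $0<\eta<\frac16$, and choose an integer $J$
and a number $\omega$ with
\[
2^{-J}\le\tfrac16-\eta,\qquad\omega=2^{-2J-3}.\tag{4.1}
\]
Let $Q$ be large, $y=Q^\omega$ and $1\le D\le y$. We shall bound the sum $\Sigma$ of
$|K(c;q)|$ over the $y$-smooth $q$ with $Q^{1/2}<q\le Q$ and $(q,c)=1$. Fix
$\delta>0$, and suppose for the present that $D>Q^\delta$. Implied constants may
depend on $\eta$ and $\delta$.

Let $s$ be the largest integer with $D^{s2^J}\le Q^{3/4}$, so that
$1\le s\le1/\delta$. Put
\[
V_j=D^{s2^j}\quad(0\le j\le J),\qquad V=V_J.\tag{4.2}
\]
Then $Q^{3/4}y^{-2^J}<V\le Q^{3/4}$. In particular $V\ge Q^{1/2}$, and
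\[
y\le V^{2\omega},\qquad V^{4/3}\le Q\le V^{4/3}y^{2^{J+1}}.\tag{4.3}
\]
Expand $K(c;q)^s$ and collect the terms according to
\[
v=d_1\cdots d_s,\qquad u=\frac v{d_1}+\dots+\frac v{d_s}.\tag{4.4}
\]
If $p\,\|\,v$, then $p$ divides all the summands of $u$ except one, so $p\nmid u$.
Each $v$ arises $O(Q^\eps)$ times. Hence there is a function $\nu_0$ of type
$(U_0,V_0)$, with $U_0=sV_0$, such that for all $q$
\[
|K(c;q)|^s\ll Q^\eps|S(\nu_0;q)|.\tag{4.5}
\]

Next we factor the moduli. Let $q$ occur in $\Sigma$. For $j=0,\dots,J-1$ in turn,
let $q_j$ be the largest divisor of $q/(q_0\cdots q_{j-1})$ not exceeding
$V_j^{2/3}$. Since
\[
\prod_{j<J}V_j^{2/3}=(V/V_0)^{2/3}\le Q^{1/2}<q,\tag{4.6}
\]
a prime factor is left over at each stage. That prime is at most $y$, so the
maximality of $q_j$ gives $q_j>V_j^{2/3}/y$. Thus $q=q_0\cdots q_{J-1}r$ with
$q_j\sim B_j$, $r\le R$ and $(r,c)=1$. Here $(B_0,\dots,B_{J-1})$ is one of
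$O((\log Q)^J)$ dyadic choices, and
\[
\max\bigl(1,V_j^{2/3}/y\bigr)\le B_j\le V_j^{2/3},\qquad
R=\frac{2^JQ}{B_0\cdots B_{J-1}}.\tag{4.7}
\]

Fix such a choice. Let $\nu_{j+1}$ be the function which Lemma 3 attaches to
$\nu_j$ and $B_j$. It is of type $(U_{j+1},V_{j+1})$, where
$U_{j+1}/V_{j+1}=(4/B_j)\,U_j/V_j$. Hence
\[
U_J=\frac{4^JsV}{B_0\cdots B_{J-1}}.\tag{4.8}
\]
For $0\le j\le J$ put
\[
A_j=\frac1{V_jB_j\cdots B_{J-1}R}
\sum_{q_j\sim B_j}\cdots\sum_{q_{J-1}\sim B_{J-1}}
\sum_{\substack{r\le R\\(r,c)=1}}|S(\nu_j;q_j\cdots q_{J-1}r)|.\tag{4.9}
\]
The smoothness condition has now been dropped, and for $j=J$ only the sum over $r$
is present. There are at most $B_j\cdots B_{J-1}R$ terms in $(4.9)$, so Cauchy's
inequality and Lemma 3 give
\[
A_j^2\ll Q^\eps\Bigl(\frac{B_j}{V_j}+A_{j+1}\Bigr)
\le Q^\eps\bigl(V_j^{-1/3}+A_{j+1}\bigr)\qquad(j<J).\tag{4.10}
\]
At the last stage, $(4.1)$, $(4.3)$ and $(4.6)$--$(4.8)$ yield
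\[
\frac{U_J}R\ll\frac VQ\le V^{-1/3},\qquad
\frac RV\ll V^{-1/3}V_0\,y^{2^{J+2}}\le V^{-1/3+2^{1-J}}\le V^{-2\eta}.\tag{4.11}
\]
Lemma 4 therefore gives $A_J\ll Q^\eps V^{-\eta}$. Since $V_{j+1}=V_j^2$, downward
induction in $(4.10)$ shows that
\[
A_j\ll Q^\eps V_j^{-\eta}\qquad(0\le j\le J).\tag{4.12}
\]
We take $j=0$, sum over the choices of the $B_j$, and use H\"older's inequality
together with $(4.5)$. The outcome is
\[
(\Sigma/Q)^s\ll Q^\eps V_0^{1-\eta}=Q^\eps D^{s(1-\eta)}.\tag{4.13}
\]
The omitted moduli $q\le Q^{1/2}$ contribute at most $Q^{1/2}D\le Q$. In the omitted
case $D\le Q^\delta$, the trivial bound $QD$ is at most $Q^{1+\delta}D^{1-\eta}$. As
$\delta$ is arbitrary, we have established our main estimate.

\begin{stmt}{Lemma 5}
Let $0<\eta<\frac16$, and let $\omega$ be as in $(4.1)$. For $1\le D\le Q^\omega$,
uniformly in the integer $c$ and in the coefficients $|\alpha_d|\le1$,
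\[
\sum_{\substack{q\le Q,\ (q,c)=1\\q\ \text{is}\ Q^\omega\text{-smooth}}}
\Bigl|\sum_{\substack{d\le D\\(d,q)=1}}\alpha_d\,
e\Bigl(\frac{c\bar d}q\Bigr)\Bigr|\ll_{\eta,\eps}Q^{1+\eps}D^{1-\eta}.\tag{4.14}
\]
\end{stmt}

For small $k$ we shall use instead a standard estimate for long sums, which we
derive for completeness. Fix $q_1\le Q_1$ with $(q_1,c)=1$, and let $q_2,q_2'$ run
over the integers up to $Q_2$ which are prime to $c$. Replace absolute values by
unimodular coefficients and apply Cauchy's inequality in $d$. This gives
\[
\Bigl(\sum_{q_2}|K(c;q_1q_2)|\Bigr)^2\le D\sum_{q_2,q_2'}
\Bigl|\sum_{\substack{d\le D\\(d,m)=1}}e\Bigl(\frac{c'\bar d}m\Bigr)\Bigr|,
\tag{4.15}
\]
where $m=q_1q_2q_2'$ and $c'=c(q_2'-q_2)$. By completion and Weil's bound
[6, Corollary 11.12], the inner sum is
$\ll D(c',m)/m+(c',m)^{1/2}m^{1/2+\eps}$. If $q_2\ne q_2'$, then
$(c',m)\le\max(q_2,q_2')$, so this is
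$\ll D/\min(q_2,q_2')+(Q_1Q_2^3)^{1/2+\eps}$. We estimate the terms with $q_2=q_2'$
trivially and sum over $q_1$. Thus, for all $D,Q_1,Q_2\ge1$,
\[
\sum_{\substack{q_1\le Q_1,\ q_2\le Q_2\\(q_1q_2,c)=1}}|K(c;q_1q_2)|
\ll(DQ_1Q_2)^{1+\eps}\bigl(Q_2^{-1/2}+(Q_1Q_2^3)^{1/4}D^{-1/2}\bigr).\tag{4.16}
\]

\sect{5}
We apply these estimates to the remainder terms of the sieve. Fix a smooth function
$\psi\ge0$ with compact support in $(0,\infty)$. Take $x$ so large that every prime
factor of the $a_i$ and of the $a_ib_j-a_jb_i$ $(i\ne j)$ divides $W$. Let $b$ be a
residue class modulo $W$. Whenever $Wm_1\cdots m_k$ is square-free, put
\[
E(m_1,\dots,m_k)=\sum_{\substack{n\equiv b\ (\mathrm{mod}\ W)\\
m_i\mid L_i(n)\ (1\le i\le k)}}\psi\Bigl(\frac nx\Bigr)
-\frac x{Wm_1\cdots m_k}\int\psi.\tag{5.1}
\]
Fix $\theta=(\theta_1,\dots,\theta_k)\in(0,1)^k$, and write
$|\theta|=\theta_1+\dots+\theta_k$. We consider
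\[
\cE=\sum_{\substack{m_i\le x^{\theta_i}\ (1\le i\le k)\\
Wm_1\cdots m_k\ \text{square-free}}}
\beta_1(m_1)\cdots\beta_k(m_k)E(m_1,\dots,m_k),\qquad|\beta_i|\le1.\tag{5.2}
\]
Call $\theta$ {\it acceptable} if there is a $\delta>0$ such that
$\cE\ll x^{1-\delta}$ for each fixed $\psi$, uniformly in $b$ and the $\beta_i$.

Let $D=x^{\theta_1}$, and let $\cQ$ be the set of all products $m_2\cdots m_k$ with
$m_i\le x^{\theta_i}$. This set contains every divisor of each of its elements. Put
\[
\cK=\sup_{c,\,\alpha}\sum_{\substack{q\in\cQ\\(q,c)=1}}|K(c;q)|,\tag{5.3}
\]
the supremum being over all integers $c$ and all coefficients $|\alpha_d|\le1$ in
$(1.7)$. Clearly $\cK\ge1$. We claim that
\[
\cE\ll x^\eps\cK.\tag{5.4}
\]

To see this, write $d=m_1$, $q=m_2\cdots m_k$, $W_1=a_1W$ and $L_1(n)=d\ell$. Since
$a_1L_i(n)=a_iL_1(n)+a_1b_i-a_ib_1$, the conditions of summation in $(5.1)$ become
\[
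d\ell\equiv L_1(b)\pmod{W_1},\qquad d\ell\equiv W_1\varrho\pmod q.\tag{5.5}
\]
Here $\varrho=\varrho(m_2,\dots,m_k)$ is the reduced class modulo $q$ defined by
\[
a_iW_1\varrho\equiv a_ib_1-a_1b_i\pmod{m_i}\qquad(2\le i\le k).\tag{5.6}
\]
We apply Poisson's formula in $\ell$. The zero frequency gives the term subtracted
in $(5.1)$, and so
\[
E(m_1,\dots,m_k)=\frac1{W_1q}\sum_{h\ne0}
e\Bigl(\frac{hL_1(b)\overline{dq}}{W_1}+\frac{h\varrho\bar d}q\Bigr)
\int\psi\Bigl(\frac{td-b_1}{a_1x}\Bigr)e\Bigl(\frac{-ht}{W_1q}\Bigr)\,
\mathrm dt.\tag{5.7}
\]

Split $(5.2)$ into $O((\log x)^2)$ parts in which $d\sim D'$ and $q\sim Q'$. The
integrand in $(5.7)$ is then supported on $|t|\ll x/D'$. As $W_1=x^{o(1)}$, repeated
partial integration shows that the terms with $|h|>H=x^{\eps-1}D'Q'$ contribute
$O(1)$ in total. In the other terms we fix $h$, $t$, and the class of $d$ modulo
$W_1$. Up to a bounded factor, the sum over $d$ is then $K(h\varrho;q)$, with
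coefficients $\alpha_d$ that do not depend on $m_2,\dots,m_k$. Since
$Hx/(D'Q')=x^\eps$, we obtain
\[
\cE\ll x^\eps\Bigl(1+\sup_{h,\,\alpha}
\sum_{m_2,\dots,m_k}|K(h\varrho;q)|\Bigr),\tag{5.8}
\]
where $0<|h|\le x^k$ and the $m_i$ are restricted as in $(5.2)$.

The class $\varrho$ still depends on the factorization of $q$. We remove this
dependence by averaging over systems of residues, as in [12]. For each prime
$p\le x$ with $p\nmid W$, choose $i(p)\in\{2,\dots,k\}$ uniformly and independently
at random. Take an integer $z$ such that
\[
a_{i(p)}W_1z\equiv a_{i(p)}b_1-a_1b_{i(p)}\pmod p\tag{5.9}
\]
for all these primes. Given $m_2,\dots,m_k$, consider the event that $i(p)=i$
whenever $p\mid m_i$. Its probability is $\prod_{p\mid q}(k-1)^{-1}\gg x^{-\eps}$,
and on it we have $z\equiv\varrho\pmod q$, so that $(z,q)=1$. Different
factorizations of the same $q$ give disjoint events. Taking expectations, we find
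that the sum in $(5.8)$ is
\[
\ll x^\eps\sup_z\sum_{\substack{q\in\cQ\\(q,z)=1}}|K(hz;q)|.\tag{5.10}
\]
Finally, sort the $q$ according to $g=(h,q)$. Then $K(hz;q)$ is a sum
$K(hz/g;q/g)$ whose coefficients are restricted to $(d,g)=1$. Moreover $q/g\in\cQ$
and $(hz/g,q/g)=1$. Thus the sum in $(5.10)$ is at most $\tau(|h|)\cK$, and $(5.4)$
follows.

\medskip
We have three bounds for $\cK$. The first is the trivial bound
$\cK\le x^{|\theta|}$.

For the second, suppose that $|\theta|\ge1$ and that every $\theta_i$ is at most
$\omega/2$. Renumber the forms so that $\theta_1$ is the largest coordinate, and put
$Q=x^{|\theta|-\theta_1}\ge x^{1/2}$. Then $D\le Q^\omega$, and every element of $\cQ$
is $Q^\omega$-smooth. Lemma 5 gives $\cK\ll x^{|\theta|-\eta\theta_1+\eps}$.

For the third, let $k\ge4$, and renumber so that $\theta_2$ is the least of
$\theta_2,\dots,\theta_k$. Then $\theta_2\le(|\theta|-\theta_1)/3$. Taking
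$Q_2=x^{\theta_2}$ and $Q_1=x^{|\theta|-\theta_1-\theta_2}$ in $(4.16)$, we get
\[
\cK\ll x^\eps\bigl(x^{|\theta|-\theta_2/2}
+x^{(17|\theta|-11\theta_1)/12}\bigr).\tag{5.11}
\]
Inserting these bounds into $(5.4)$, we reach the following conclusion.

\begin{stmt}{Lemma 6}
Let $0<\eta<\frac16$, and let $\omega$ be as in $(4.1)$. A point
$\theta\in(0,1)^k$ is acceptable for every $\cL$ if it satisfies any one of the
conditions
\begin{gather*}
|\theta|<1;\tag{5.12}\\
\max_i\theta_i\le\omega/2\quad\text{and}\quad
|\theta|-\eta\max_i\theta_i<1;\tag{5.13}\\
k\ge4,\quad|\theta|-\tfrac12\min_{i\ge2}\theta_i<1\quad\text{and}\quad
17|\theta|-11\theta_1<12.\tag{5.14}
\end{gather*}
\end{stmt}

\sect{6}
It remains to choose the sieve weights. Let $\cS$ be a non-empty open subset of
$(0,\frac12)^k$ such that $t+t'$ is acceptable for every $\cL$ whenever
$t,t'\in\cS$. We shall show that
\[
C_k\le\frac1{\vol(\cS)}.\tag{6.1}
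\]
The simplex $|t|<\frac12$ would give back $(1.4)$.

Take finitely many disjoint closed boxes in $\cS$, with sides parallel to the axes.
For the $j$th box take a product $g_{j,1}(t_1)\cdots g_{j,k}(t_k)$ supported in it,
where the $g_{j,i}$ are smooth and $0\le g_{j,i}\le1$. Let $G$ be the sum of these
products, so that $0\le G\le1$. The choices can be made so that $X=\int G$ is
positive and as close to $\vol(\cS)$ as we please. Fix them, and put
\[
F_{j,i}(t)=\int_t^\infty g_{j,i}(u)\,du,\qquad
\Lambda(n)=\sum_j\prod_{i=1}^k\ \sum_{d\mid L_i(n)}\mu(d)
F_{j,i}\Bigl(\frac{\log d}{\log x}\Bigr).\tag{6.2}
\]
Suppose that $\psi(n/x)\ne0$ and that all the $L_i(n)$ are prime. For large $x$ these
primes exceed $x^{1/2}$. Hence $\Lambda(n)=X$, and $n$ lies in a class $b$ modulo $W$
with $(L_1(b)\cdots L_k(b),W)=1$.

Fix such a class, and expand $\Lambda(n)^2$, writing $m_i=[d_i,d_i']$. A common prime
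factor of two of the $L_i(n)$ would divide $W$, so only tuples with
$Wm_1\cdots m_k$ square-free occur. For each pair $j,j'$ the coefficient of
$(m_1,\dots,m_k)$ is a product of functions of the separate $m_i$. The $i$th function
is $O(x^\eps)$ and is supported on $m_i\le x^{t_i+t_i'}$, where $t,t'\in\cS$ are the
upper corners of the two boxes. The remainder terms therefore contribute
$O(x^{1-\delta})$ for some $\delta>0$. Lemma 2 evaluates the main terms, and we get
\[
\sum_{n\equiv b\ (\mathrm{mod}\ W)}\psi\Bigl(\frac nx\Bigr)\Lambda(n)^2
=\Bigl(\int\psi\int G^2+o(1)\Bigr)\frac xW
\Bigl(\frac W{\varphi(W)\log x}\Bigr)^k,\tag{6.3}
\]
uniformly in $b$. There are $W\prod_{p\mid W}(1-N(p)/p)$ classes $b$, and
$\int G^2\le X$. Hence
\[
\sum_{\substack{n\\L_1(n),\dots,L_k(n)\ \text{prime}}}\psi\Bigl(\frac nx\Bigr)
\le\Bigl(\frac1X\int\psi+o(1)\Bigr)\mathfrak S(\cL)\frac x{(\log x)^k}.\tag{6.4}
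\]
We let $\psi$ approximate the indicator function of $[\frac12,1]$ from above, and sum
over dyadic intervals. This proves $(6.1)$.

\medskip
For large $k$ we take
\[
\cS=\Bigl\{t\in(0,\omega/4)^k:\ 2|t|-\eta\max_it_i<1\Bigr\}.\tag{6.5}
\]
If $t,t'\in\cS$, then
\[
|t+t'|<1+\frac\eta2\bigl(\max_it_i+\max_it_i'\bigr)
\le1+\eta\max_i(t_i+t_i'),\tag{6.6}
\]
so $t+t'$ satisfies $(5.13)$. Let $u$ be uniformly distributed on the simplex
$u_i>0$, $|u|=1$, and put $u^*=\max_iu_i$. Integration along rays gives
\[
\vol(\cS)=\frac1{k!}\,\mathbb E\Bigl[
\min\Bigl(\frac1{2-\eta u^*},\frac\omega{4u^*}\Bigr)^{k}\Bigr].\tag{6.7}
\]
We may write $u_i=Y_i/(Y_1+\dots+Y_k)$, with independent exponential variables $Y_i$
of mean $1$. For $\lambda>0$, the probability that $\max_iY_i\le\lambda\log k$ is
$(1-k^{-\lambda})^k$. Together with the law of large numbers, this shows that
$ku^*/\log k\to1$ in probability. Thus, for any fixed $\lambda<1$, we have
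\[
\lambda\frac{\log k}k\le u^*\le2\frac{\log k}k\tag{6.8}
\]
with probability tending to $1$. When $(6.8)$ holds and $k$ is large, the minimum in
$(6.7)$ is its first entry, whose $k$th power is at least
$2^{-k}\exp(k\eta u^*/2)$. Hence, as $k\to\infty$,
\[
\vol(\cS)\ge(1-o(1))\frac{k^{\lambda\eta/2}}{2^kk!}.\tag{6.9}
\]
Here $\lambda\eta/2$ can be made arbitrarily close to $\frac1{12}$.

For an arbitrary $k\ge4$ we take instead the union of the simplex
$\{t\in(0,\frac12)^k:|t|<\frac12\}$ and the set defined by
\[
t_1>0.47,\qquad t_i>\frac1{100k}\quad(2\le i\le k),\qquad
|t|<\frac12+\frac1{400k}.\tag{6.10}
\]
This union is an open subset of $(0,\frac12)^k$. The sum of two points of the simplex
satisfies $(5.12)$. If one of the two points lies in $(6.10)$, their sum $\theta$ has
$\theta_1>0.47$, $\min_{i\ge2}\theta_i>1/(100k)$ and $|\theta|<1+1/(200k)$, so it
satisfies $(5.14)$. The set $(6.10)$ contains the point with $t_1=0.48$ and
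$t_i=0.02/(k-1)$ for $i\ge2$, which lies on the face $|t|=\frac12$. The volume of the
union therefore exceeds $1/(2^kk!)$.

With these two choices in $(6.1)$, the proof of our result is complete.

\begin{stmt}{Theorem}
Let $\gamma<\frac1{12}$. There is a $k_0(\gamma)$ such that, for every
$k\ge k_0(\gamma)$ and every fixed admissible system $\cL$ of $k$ forms $(1.1)$,
\[
\pi(x;\cL)\le\bigl(k^{-\gamma}\,2^kk!+o(1)\bigr)\,
\mathfrak S(\cL)\frac x{(\log x)^k}\qquad(x\to\infty).\tag{6.11}
\]
Moreover, $C_k<2^kk!$ for every $k\ge4$.
\end{stmt}

\noindent{\it Remark.} The cases $k=2,3$ are covered by $(1.5)$. Hence there is an
absolute constant $\gamma_0>0$ such that $C_k\le k^{-\gamma_0}2^kk!$ for all $k\ge2$.

\medskip
\noindent{\it Concluding Remark.} The exponent $\frac1{12}$ is half of the exponent
in Lemma 5. The halving occurs in $(6.6)$, because the two factors of the sieve
weight usually have their largest divisors attached to different forms. For the
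linear sieve, altering the support of the weights has proved profitable (see
Lichtman [8]), and we make no claim that $(6.5)$ is optimal here. Our argument draws
its cancellation from one form at a time, and it leaves open whether
$C_k\le(2-c)^kk!$ for some $c>0$ and all large $k$.

\bigskip
\noindent{\bf References}
\begin{itemize}
\item[{[1]}] J. Bourgain and M.Z. Garaev. Kloosterman sums in residue rings.
Acta Arith., {\bf 164} (2014), 43--64. arXiv:1309.1124.
\item[{[2]}] T. Dubbe. Explicit bounds for prime $k$-tuplets. arXiv:2409.04261.
\item[{[3]}] J. Friedlander and H. Iwaniec. The Brun--Titchmarsh theorem. Analytic
Number Theory (Kyoto, 1996), London Math. Soc. Lecture Note Ser., {\bf 247},
Cambridge Univ. Press 1997, pp.~85--93.
\item[{[4]}] H. Halberstam and H.-E. Richert. Sieve Methods. Academic Press,
London 1974.
\item[{[5]}] D.R. Heath-Brown. The largest prime factor of $X^3+2$. Proc. London
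Math. Soc. (3), {\bf 82} (2001), 554--596.
\item[{[6]}] H. Iwaniec and E. Kowalski. Analytic Number Theory. Amer. Math. Soc.
Colloq. Publ., {\bf 53}, Providence 2004.
\item[{[7]}] A.A. Karatsuba. Analogues of Kloosterman sums. Izv. Math., {\bf 59}
(1995), 971--981.
\item[{[8]}] J.D. Lichtman. A modification of the linear sieve, and the count of
twin primes. arXiv:2109.02851.
\item[{[9]}] J. Maynard. Small gaps between primes. Ann. of Math. (2), {\bf 181}
(2015), 383--413.
\item[{[10]}] Y. Motohashi and J. Pintz. A smoothed GPY sieve. Bull. London Math.
Soc., {\bf 40} (2008), 298--310.
\item[{[11]}] A. Pascadi. On the exponents of distribution of primes and smooth
numbers. arXiv:2505.00653.
\item[{[12]}] D.H.J. Polymath. Variants of the Selberg sieve, and bounded intervals
containing many primes. Res. Math. Sci., {\bf 1} (2014), Art.~12. arXiv:1407.4897.
\item[{[13]}] M.P. Young. The large sieve for self-dual Eisenstein series of varying
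levels. arXiv:2208.03358.
\item[{[14]}] Y. Zhang. Bounded gaps between primes. Ann. of Math. (2), {\bf 179}
(2014), 1121--1174.
\end{itemize}

\end{document}
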